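\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\heading}[1]{\medskip\noindent{\bf #1.\ }}

\begin{document}

\title{Spotting Long Cycles in Hamiltonian Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every fixed $\eps>0$, a cycle of length at least $n^{1-\eps}$ can be found in deterministic polynomial time in any undirected Hamiltonian graph on $n$ vertices. No bound on the degrees is assumed. The best previous guarantee was $n^{\Omega(1/\log\log n)}$, due to Feder and Motwani. Little room remains, since it is known that length $n/2^{\log^{1-\eps}n}$ cannot be reached unless NP has quasi-polynomial time algorithms. As an application, in a graph that has a spanning tree with at most $l$ leaves we find in polynomial time a tree with at most $l$ leaves and at least $n^{1-\eps}$ vertices.
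\end{abstract}

\section{Introduction}

This paper is about the following question. An undirected graph $G$ on $n$ vertices is promised to be Hamiltonian. How long a cycle of $G$ can we find in polynomial time? More generally, if $G$ has a spanning tree with few leaves, how large a tree with few leaves can we find?

Our starting point is the {\sc $(k,l)$-Tree} problem of Bj\"orklund, Kamat, Kowalik and Zehavi~\cite{BKKZ}, which asks for a subtree with $k$ vertices and $l$ leaves. It contains {\sc $k$-Path} and {\sc Hamiltonian Path}. They solve it in time $O^*(1.657^k2^{l/2})$, so in polynomial time their algorithm reaches $k=O(\log n)$, even if a spanning solution exists. We show that under this promise one can reach $k=n^{1-\eps}$ with at most $l$ leaves.

\subsection{Related Work}

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Reference & Graph $G$ & Length found\\ \hline\hline
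Alon et al.~\cite{AYZ} & any & $\Omega(\log L)$\\ \hline
Vishwanathan~\cite{Vis} & Hamiltonian & $\Omega((\log n/\log\log n)^2)$\\ \hline
Bj\"orklund and Husfeldt~\cite{BH} & any & $\Omega((\log L/\log\log L)^2)$\\ \hline
Gabow~\cite{Gabow} & any & $\exp(\Omega(\sqrt{\log L/\log\log L}))$\\ \hline
Gabow and Nie~\cite{GN} & any & $\exp(\Omega(\sqrt{\log L}))$\\ \hline
Feder and Motwani~\cite{FM} & Hamiltonian & $n^{\Omega(1/\log\log n)}$\\ \hline
{\bf This paper} & {\bf Hamiltonian} & $\boldsymbol{n^{1-\eps}}$\\ \hline
\end{tabular}
\caption{Polynomial-time algorithms for long paths or cycles in undirected graphs of unrestricted degree. Here $L$ is the optimum.}
\label{tab:known}
\end{table}

Table~\ref{tab:known} shows the progress on our question. For 3-connected graphs of bounded degree, cycles of length $n^c$ can be found, with a constant $c<1$ that depends on the degree~\cite{FMS,CGYZ}.

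On the negative side, Karger, Motwani and Ramkumar~\cite{KMR} ruled out a constant approximation ratio for the longest path, and conjectured that a ratio of $n^\delta$ is NP-hard for some $\delta>0$. Bazgan, Santha and Tuza~\cite{BST} showed that even in cubic Hamiltonian graphs the ratio $2^{O(\log^{1-\eps}n)}$ is out of reach unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^{1/\eps}n)})$. In Hamiltonian {\em digraphs} it is NP-hard to find a path of length $n^\eps$~\cite{BHK}.

Exact algorithms have recently moved far beyond the $O^*(1.657^n)$ bound of Bj\"orklund~\cite{Bj}. Following the announced refutations of the Exponential Time Hypothesis, subexponential algorithms were given for Hamiltonicity~\cite{KKN} and for undirected {\sc $k$-Path}~\cite{ELSX}. In polynomial time they reach only slightly more than $\log n$ vertices, and we do not use them.

There has also been recent progress on the existence of long cycles in vertex-transitive graphs~\cite{LM,MZ} and in tough graphs~\cite{SV}. Such results cannot be applied to a Hamiltonian graph directly. The relaxed conditions one would try to use, 1-toughness and 3-connectivity, are compatible with logarithmic circumference~\cite{BHJV}.

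\subsection{Our Contribution}

For every fixed $\eps>0$ we give a deterministic polynomial-time algorithm that finds a cycle of length $n^{1-\eps}$ in a Hamiltonian graph (Theorem~\ref{thm:main}). The consequences for paths and trees are in Section~\ref{sec:cor}. Unless $\mathrm P=\mathrm{NP}$, it follows that the conjecture of~\cite{KMR} fails for Hamiltonian graphs, although the hardness results above hold for them. Our proof does use the spanning promise, and the conjecture for arbitrary graphs is not settled here. The degree of the polynomial grows very fast as $\eps$ decreases.

The algorithm keeps a family of disjoint paths. Each step makes them longer by some factor $g$ while losing at most a factor $g^\eps$ in their total weight. There are three main ingredients.

\heading{Merging or Separating}
Well-connected disjoint cycles can be merged with very little loss. When merging gets stuck, we obtain a separator with a constant number of vertices per cycle. The hidden Hamiltonian cycle then visits a typical cycle of ours only a bounded number of times.

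\heading{Following the Hidden Cycle}
In the separated case we prove that many of our paths can be threaded, in groups of constant size, onto pieces of the hidden cycle. Either the groups can be confined to parts of the graph in which exhaustive search finds them, or the graph is well connected at a larger scale and merging resumes.

\heading{Remembering Earlier Steps}
A path may run through a narrow dead end that every long cycle has to enter and leave. It must then be rebuilt, and rebuilding a path of length $\ell$ from scratch costs a small power of $\ell$. We cannot pay this in every step. We therefore keep a tower of all earlier paths and show that, with its help, the losses do not accumulate.

\medskip
Several ideas have clear ancestors. Lemma~\ref{lem:three} is a weighted version, with a worse constant, of a theorem of Bondy and Locke~\cite{BL}. Lengthening a family of disjoint cycles by exchanging arcs for connecting paths is also central to the work of Ma and Zhao~\cite{MZ}. Cycles through a few prescribed vertices were used as a subroutine for our problem by Gabow~\cite{Gabow}.

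\subsection{Notation}

Graphs are undirected, and disjoint means vertex-disjoint. To {\em cut} a path or cycle is to partition its vertices into consecutive subpaths. A {\em separation} is a pair $(A,B)$ of sets covering the vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its order is $|A\cap B|$. A set $Z$ {\em separates} a family of vertex sets if no component of $G-Z$ meets two of them. If two disjoint paths are joined by disjoint paths whose ends occur in the same order on both, a single path traverses all the joining paths. We call it the {\em zigzag}.

We fix $0<\eps<1/2$ and put $\gamma=\eps/2$ and $\delta=\eps/64$. Constants may depend on $\eps$. ``We can find'' means in deterministic polynomial time. Random choices made by the algorithm are derandomized by conditional expectations, or by trying all points of a polynomial-size space with bounded independence~\cite{ABI}. We use two further tools.

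\begin{enumerate}
\item[(T1)] For a fixed number of terminal pairs, disjoint paths joining them can be found whenever they exist~\cite{RS}. Hence, given a bounded number of disjoint paths, we can find a cycle containing all of them, or disjoint paths containing prescribed groups of them, if these exist. It suffices to try all orders and orientations.
\item[(T2)] Given disjoint vertex sets $S_1,\dots,S_q$, consider the paths that join two different sets and have no inner vertex in $\bigcup S_i$. We can find some number $\nu$ of disjoint such paths, together with at most $2\nu$ vertices that meet all such paths. This follows from Mader's theorem~\cite{Mader} in its algorithmic form~\cite{Lovasz,CCG}.
\end{enumerate}

\section{Paths, Cycles and Small Cuts}

The lemmas of this section hold in every graph $G$.

\subsection{From a Path to a Cycle}

\begin{lemma}\label{lem:three}
Let a path be cut into three parts $A,S,B$, in this order, and let $w\ge1$ vertices of $S$ be marked. If $G$ has three disjoint $A$--$B$ paths, we can find a cycle with at least $w/8$ marked vertices.
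\end{lemma}

\begin{proof}
Contract $A$ to a vertex $u$ and $B$ to a vertex $v$, keeping parallel edges. The path becomes a $u$--$v$ path $P$, and there are three internally disjoint $u$--$v$ paths $R_1,R_2,R_3$, the {\em rails}. A {\em rung} is a subpath of $P$ with at least one edge whose ends lie on the rails and whose edges and inner vertices do not. We apply two moves as long as possible.
\begin{enumerate}
\item[(M1)] If a rung has both ends on one rail, substitute it for the part of the rail between these ends.
\item[(M2)] Suppose that $x$ precedes $x'$ on $R_i$, that $y$ precedes $y'$ on $R_j$, and that rungs join $x$ to $y'$ and $x'$ to $y$. Delete $R_i[x,x']$ and $R_j[y,y']$ and add the two rungs.
\end{enumerate}
As $P$ contains no cycle, each move deletes a rail edge outside $P$, and it adds no such edge. So the process ends in polynomial time. Then every rung joins inner vertices of two different rails, and the rungs between two given rails are linearly ordered. A vertex is an end of at most two rungs, so taking every second rung in this order gives disjoint rungs.

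If the rails contain $w/4$ marked vertices, two of them form a cycle with $w/6$ marked vertices. Otherwise the rungs between some two rails have $w/4$ marked inner vertices, and a disjoint family of them has $w/8$. The zigzag through this family forms a cycle with the third rail. In both cases the cycle lifts to $G$ along subpaths of $A$ and $B$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let a path $P$ be cut into parts $S_1,\dots,S_q$, where $q\ge5$ is odd, each with at least $w\ge1$ marked vertices. We can find either a cycle with $w/8$ marked vertices, or sets $X_3,X_5,\dots,X_{q-2}$ of at most four vertices each with the following property. If each $D_i$ is a component of $G-X_i$ that meets $S_i$, then the $D_i$ are disjoint, no $D_i$ meets any $X_{i'}$, and $D_i$ meets $P$ only in $S_{i-1}\cup S_i\cup S_{i+1}$.
\end{lemma}

\begin{proof}
For each even $i$, apply Menger's theorem to the parts before $S_i$ and the parts after it. If we get three disjoint paths, we use Lemma~\ref{lem:three}. Otherwise consider the separations $(A,B)$ with the earlier parts in $A$ and the later parts in $B$. Let $(A_i,B_i)$ be the one of minimum order with $A_i$ minimal and $B_i$ maximal. Its order is at most two.

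For $i<i'$, the separations $(A_i\cap A_{i'},B_i\cup B_{i'})$ and $(A_i\cup A_{i'},B_i\cap B_{i'})$ are candidates for $i$ and $i'$ with the same total order. Both therefore have minimum order, so $A_i\subseteq A_{i'}$ and $B_i\supseteq B_{i'}$.

For odd $i$ put $X_i=(A_{i-1}\cap B_{i-1})\cup(A_{i+1}\cap B_{i+1})$. Since $S_i\subseteq B_{i-1}\cap A_{i+1}$, the component $D_i$ avoids $A_{i-1}\cup B_{i+1}$. This gives all the claims.
\end{proof}

\subsection{Merging Cycles}

\begin{lemma}\label{lem:merge}
There is an integer constant $K\ge5$ for which the following holds. Suppose that $m\ge2$ disjoint cycles carry $W\ge m/\delta$ disjoint subpaths, called beads. We can find either
\begin{enumerate}
\item[(1)] $m'$ disjoint cycles, $1\le m'<m$, carrying at least $W(m'/m)^{\eps/4}$ of the beads, or
\item[(2)] $\nu\ge m/4$ of the given cycles, each carrying at least $\delta W/m$ beads, and a set of at most $K\nu$ vertices that separates them.
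\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=W/m$. For (1) it suffices to reduce the number of cycles by some $x\ge1$ while losing at most $16\delta xw$ beads, because $1-16\delta x/m\ge(1-x/m)^{\eps/4}$. In particular we may assume that every cycle carries at least $\delta w$ beads.

Cut the cycles into {\em arcs} of at most $b=\ceil{\delta w}\le2\delta w$ beads, splitting no bead. We need at most $2m/\delta$ arcs. At least $m/2$ cycles are {\em light}, meaning that they carry at most $2w$ beads. A light cycle has at most $3/\delta$ arcs. Put $d=\ceil{600/\delta}$, $p=\ceil{2048/\delta}+1$ and $K=\ceil{192pd/\delta}$.

For each light cycle $C_i$ add a set $S_i$ of $2K$ new vertices adjacent to all of $C_i$, and apply (T2). Suppose that we get fewer than $Km/8$ paths. Then a set $Z$ of fewer than $Km/4$ vertices meets all of them. At most $m/8$ of the sets $S_i$ lie inside $Z$, and $Z\cap V(G)$ separates the other light cycles. This is (2).

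Otherwise orient each path, say from $S_i$. Keep the subpath that ends at its first vertex on a cycle other than $C_i$ and starts at its last earlier vertex on $C_i$. Call this a {\em connector owned by} $C_i$. The connectors are disjoint, their interiors avoid the cycles, and a cycle owns at most $2K$ of them.

Declare some light cycles {\em active} and all other cycles {\em passive}, so that a quarter of the connectors lead from an active owner to a passive cycle. A random choice achieves this in expectation. Then $a\ge m/128$ active cycles own at least $K/64$ such connectors each. Each of them has an arc in which at least $\delta K/192\ge pd$ of these connectors start. We consider only these arcs and connectors.

If two connectors from one active arc end in the same passive arc, delete the subpaths between their ends in both arcs and add the connectors. This merges two cycles and loses at most $2b$ beads. So assume that this does not happen.

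Number the passive arcs consecutively, going once around each passive cycle. For each of the $a$ active cycles keep $d$ connectors that end in arcs with the same number modulo $p$. Subdivide the passive arcs into at most $2m/\delta+a$ subarcs, each with at most $d$ connector ends. The active arcs and the passive subarcs are the nodes of a bipartite graph whose edges are the connectors. It has $da$ edges, maximum degree $d$, and at most $2a+2m/\delta\le da/2$ nodes. Take a maximal family of disjoint cycles in it, covering $h$ nodes on each side. The other nodes induce a forest, so $da\le2dh+da/2$, and $h\ge m/512$.

At each covered node delete the subpath between the ends of its two chosen connectors, and add these connectors. The result is again a family of disjoint cycles, and at most $2hb\le4\delta hw$ beads are lost. The $h$ active cycles have become $h$ paths. Let $u$ be the number of passive cycles that were opened.

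Every new cycle contains one of the $h$ paths. If it contains only one, it also contains a stretch of a passive cycle between two connectors with the same owner. At most $u$ such stretches pass from the last arc of a cycle to its first. Every other one contains $p-1$ whole arcs, so there are at most $2m/(\delta(p-1))\le h/2$ of those. Hence at most $(h+u+h/2)/2$ new cycles replace $h+u$ old ones. The number of cycles drops by $x\ge h/4$, as required.
\end{proof}

\subsection{Packing Paths through Terminal Edges}

Let the edges of a matching be declared {\em terminal}. A {\em $t$-path} is a path with $t$ terminal edges. We need only a crude approximation for packing $t$-paths.

\begin{lemma}\label{lem:pack}
For every constant $t$ there is a constant $f(t)$ such that, if $G$ has $p$ disjoint $(2t+1)$-paths, we can find $p/f(t)$ disjoint $t$-paths.
\end{lemma}

\begin{proof}
We maintain a family $\mathcal Q$ of disjoint $t$-paths, which we keep maximal using (T1). An {\em ear} is a path that contains a terminal edge and shares with $\mathcal Q$ its two ends and nothing else. Consider one of the $p$ given paths that shares no terminal edge with $\mathcal Q$. By maximality it meets $\mathcal Q$ both before and after its middle terminal edge, so it contains an ear. Hence there are $p-t|\mathcal Q|$ disjoint ears.

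Greedily choose a maximal set of terminal edges outside $\mathcal Q$ whose ends can all be joined to $V(\mathcal Q)$ by disjoint paths. The vertex sets that can be so joined are the independent sets of a matroid, a gammoid. So the greedy set has at least half the maximum size, and we obtain $E\ge(p-t|\mathcal Q|)/2$ disjoint ears. Let $\Delta$ be large in terms of $t$. It remains to enlarge $\mathcal Q$ whenever $E>2(t+1)\Delta|\mathcal Q|$.

Cut the paths of $\mathcal Q$ into at most $3E/\Delta$ intervals with at most $\Delta$ ends of ears each. View the ears as edges or loops on the intervals. Any $E/2$ of them contain a subgraph in which every interval is incident with at least $\Delta/6$ ears. Take a maximal path in this subgraph. If it has $t$ edges, it gives a path of $G$ through $t$ ears. Otherwise $\Delta/(6t)$ ears join its last interval to a single interval, possibly to itself.

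If the two intervals differ, the Erd\H os--Szekeres theorem gives a zigzag through $t$ of these ears. If they coincide, either $t$ of the ears have disjoint spans and can be traversed in turn, or many span a common edge and we are in the previous case.

Thus we find a path through $t$ ears that uses at most $t+1$ intervals. Delete these intervals with their ears, and repeat while $E/2$ ears remain. This gives at least $E/(2(t+1)\Delta)>|\mathcal Q|$ disjoint paths, which we trim to $t$-paths and take as the new $\mathcal Q$.
\end{proof}

\section{Cycles through Forced Edges}

In this section we show how a long path can be turned into a long cycle that fits into its surroundings.

\subsection{Frames}

A {\em frame} on a set $U\subseteq V(G)$ is a graph $J$ consisting of $G[U]$, at most four {\em outer} vertices from $V(G)\setminus U$, the edges of $G$ between them and $U$, and a matching $F$ of {\em forced} edges on the outer vertices. Forced edges need not be edges of $G$. A cycle of $J$ is {\em valid} if it contains $F$. The frame is {\em good} if it has a valid Hamiltonian cycle. We regard $G$ itself as a frame on $V(G)$.

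A {\em system of pieces} in $J$ with {\em hub set} $Z$ is a family of at least two disjoint connected sets $D\subseteq U$. Each comes with a set $X_D\subseteq U$ of at most four vertices such that all neighbours of $D$ in $J$ lie in $X_D\cup Z$. No piece may meet $Z$ or any $X_{D'}$. The {\em frames of} $D$ are the frames on $D$ with outer vertices in $X_D$. There are fewer than 50 of them.

Given a valid Hamiltonian cycle $H$ of $J$, a piece $D$ is {\em spoiled} if $H$ has an edge from $D$ to $Z\setminus X_D$. At most $2|Z|$ pieces are spoiled.

\begin{lemma}\label{lem:reroute}
Let $\mathcal D$ be a set of unspoiled pieces, and suppose that a valid cycle is given in every good frame of every $D\in\mathcal D$. Then $J$ has a valid cycle that, for each $D\in\mathcal D$, agrees with one of these cycles on the edges incident with $D$.
\end{lemma}

\begin{proof}
We modify $H$ one piece at a time. Pieces are not adjacent, so when we reach $D$ the edges incident with it are still those of $H$. They form one or two disjoint paths that cover $D$ and end in $X_D$. The other edges of the current cycle form the same number of paths between these ends.

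Take the vertices of $X_D$ on the former paths as outer vertices, and represent each of the latter paths by a forced edge. This frame is good. In its given valid cycle, replace the forced edges by the paths they represent. We obtain a cycle that retains all edges not incident with $D$, including the forced edges of $J$.
\end{proof}

A cycle in a frame on $D$ has at most four maximal subpaths inside $D$. We call a longest one its {\em main path}.

\begin{lemma}\label{lem:hook}
There are positive constants $c_1,\mu_0,p_0,W_0$ for which the following holds. Let $J$ be a good frame on $U$, and let $P$ be a path in $G[U]$ with $W\ge W_0$ marked vertices. We can find either
\begin{enumerate}
\item[(1)] a valid cycle with at least $c_1W$ marked vertices, or
\item[(2)] a system of $p\le p_0$ pieces with at most six hubs, each piece containing at least $\mu W$ marked vertices, where $\mu\ge\mu_0$ and $p\mu^{1-\gamma}\ge100$.
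\end{enumerate}
\end{lemma}

\begin{proof}
Choose an odd constant $q_1$, and then an odd constant $q_2$, so that
\[
\tfrac{q_1}{3}(6q_1)^{-(1-\gamma)}\ge100,\qquad \tfrac{q_2}{5}(162q_1q_2)^{-(1-\gamma)}\ge100 .
\]
We take $W_0$ large enough to absorb rounding.

\heading{Step 1} Cut $P$ into $q_1$ parts with almost equal numbers of marked vertices, and apply Lemma~\ref{lem:chain} in $G[U]$. If it returns the sets $X_i$, let $D_i$ contain the component of $S_i-X_i$ with the most marked vertices. This gives (2) with $p\ge q_1/3$, $\mu=1/(6q_1)$, and the outer vertices as hubs. Otherwise we have a cycle $C$ in $G[U]$ with $W/(9q_1)$ marked vertices. We are done if $F=\emptyset$, so assume that $F\neq\emptyset$.

\heading{Step 2} We find a valid cycle $R$ such that either $R$, or a path $Q$ in $G[U]-V(R)$, has $W/(27q_1)$ marked vertices. Start with any valid cycle $R$. If it meets $C$ in at most one vertex, we can take $Q$ inside $C$. Otherwise call the one or two paths of $R-F$ rails. If there are two, orient both from the first forced edge to the second. Define rungs as in Lemma~\ref{lem:three}, with $C$ in place of $P$. If there are at most two rungs, then $R$ or the interior of a rung has a third of the marked vertices of $C$.

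Suppose that there are at least three rungs. The moves (M1) and (M2) keep $R$ valid. They also decrease $|E(R)\setminus E(C)|$, since otherwise $C$ would contain a cycle with at most two rungs.

We claim that some move applies. If not, all rungs join the two rails, they are linearly ordered, and no two have the same ends. Let $x,y$ be the ends of a rung that is neither first nor last. Deleting this rung and its ends from $C$ leaves a path that contains a rail vertex before $x$ or $y$, and one after $x$ or $y$. This is impossible, because $\{x,y\}$ separates such vertices in the union of the rails and the rungs. So the moves end with at most two rungs.

If $R$ has the marked vertices we have (1), so assume that we have $Q$.

\heading{Step 3} Cut $Q$ into $q_2$ parts as in Step 1, and apply Lemma~\ref{lem:chain} in $G[U]-V(R)$.

\heading{Case 1} We get a cycle $C'$. We claim that $C'$ has two vertices $x,y$ such that each of the two $x$--$y$ paths of $C'$ lies on a valid cycle. If $J$ has three disjoint $C'$--$R$ paths, two of them end on the same rail, and we can reroute that rail through $C'$. Otherwise $J$ has a separation $(A,B)$ of order at most two with $V(C')\subseteq A$ and $V(R)\subseteq B$. Both $A\setminus B$ and $B\setminus A$ are nonempty. So the valid Hamiltonian cycle has a subpath with vertex set $A$ and interior $A\setminus B$. This subpath has no forced edge, and we can reroute it between its first and last vertex on $C'$.

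Cut $C'$ into three paths with almost equal numbers of marked vertices. One of them avoids $x$ and $y$, so it lies on a valid cycle, which (T1) finds. This gives (1).

\heading{Case 2} We get the sets $X_i$. Choose the $D_i$ as in Step 1 and keep those with $i\equiv3\pmod 4$. Consider the bipartite graph that joins each of them to its neighbours on $R$.

If this graph has a matching of size three, two sets $D_i$ and $D_{i'}$, $i<i'$, are adjacent to distinct vertices of one rail. The subpath of $Q$ from its last vertex in $D_i$ to its first vertex in $D_{i'}$ contains the whole part $S_{i+2}$. Extend it through $D_i$ and $D_{i'}$ to the rail, and reroute the rail along it. This gives (1).

Otherwise the bipartite graph has a vertex cover of size at most two. Discard the sets in the cover. Take as hubs the outer vertices and the vertices of $R$ in the cover. This gives (2) with $p\ge q_2/5$ and $\mu=1/(162q_1q_2)$.
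\end{proof}

\subsection{Towers}

Let $k_*$ be a large constant, to be fixed below. A {\em tower} consists of levels $0,1,\dots$, each of which is a set of {\em cells}. Every cell has a {\em body}, which is a connected vertex set of $G$. The bodies within one level are disjoint. All cells of level $i$ have the same {\em size} $s_i$.
\begin{itemize}
\item A {\em bead} of a cell of level $i$ is a path in its body with at least $s_i^{1-\eps}$ vertices.
\item A {\em strand} $S$ of level $i$ is a path together with $j$ disjoint subpaths that are beads of distinct cells of level $i$, its {\em children}. Its size is $js_i$, and its value is $\val(S)=j^{1-\gamma}s_i^{1-\eps}$.
\item At level 0 the bodies are single vertices and $s_0=1$.
\item A cell of level $i\ge1$ has a {\em spine}. This is a strand of level $i-1$ and size $s_i$ that lies in the body and has at least $k_*$ beads. Different spines have no common child.
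\end{itemize}
The {\em descendants} of a strand are its children and the descendants of their spines. The size of a strand is its number of descendants of level 0, so it is at most $n$. To {\em mark} a strand of level $i$ is to mark exactly $\ceil{s_i^{1-\eps}}$ vertices in each bead. Note that a spine with $k$ beads has value
\begin{equation}\label{eq:spine}
k^{1-\gamma}s_{i-1}^{1-\eps}=k^\gamma s_i^{1-\eps}\ge k_*^\gamma s_i^{1-\eps}.
\end{equation}

A set $U$ {\em splits} a cell if its body meets both $U$ and $V(G)\setminus U$. The {\em $U$-damage} of a strand is the sum of $2^h$ over its descendants that are split by $U$, where $h$ is the level of the descendant. A vertex lies in at most one body per level. Hence the cells of level at most $i$ whose bodies contain a given vertex contribute less than $2\cdot2^i$.

\subsection{From a Strand to a Valid Cycle}

\begin{lemma}\label{lem:convert}
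There is a constant $c_0>0$ such that the following holds whenever $k_*^\gamma\ge4/c_0$. Let $J$ be a good frame on $U$. Let $S$ be a strand of level $i$ inside $U$, with $j>40$ beads and $U$-damage at most $40\cdot2^i$. Then we can find a valid cycle with at least $c_0\val(S)$ vertices in $U$.
\end{lemma}

\begin{proof}
Put $j_0=\max\{W_0,500/\mu_0\}$ and $c_0=\min\{c_1,1/j_0\}$. We use induction on the size of $S$.

\heading{Case 1} $j<j_0$. If $i=0$, any valid cycle will do. Otherwise, since $j>40$, some child contributes together with its descendants less than $2^i$ to the damage. This child is not split. Its bead lies in $U$, so its spine does too. The spine has more than 40 beads and damage less than $2^i\le40\cdot2^{i-1}$. By~\eqref{eq:spine} its value is at least $j_0s_i^{1-\eps}\ge\val(S)$. We recurse on the spine.

\heading{Case 2} $j\ge j_0$. Mark $S$ and apply Lemma~\ref{lem:hook}. There are $W\ge\val(S)$ marked vertices, so we are done in outcome (1).

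In outcome (2), every piece $D$ meets at least $\mu j\ge500$ beads and has at most ten neighbours in $J$. Deleting these neighbours from $S$ destroys at most ten beads and leaves at most eleven subpaths. So $D$ contains a substrand $S_D$ with $\ceil{\mu j/12}>40$ beads, and $\val(S_D)\ge\mu^{1-\gamma}\val(S)/12$.

A cell that is split by $D$ but not by $U$ has its body inside $U$. This body contains one of the ten neighbours of $D$. Hence the $D$-damage of $S_D$ exceeds its $U$-damage by at most $20\cdot2^i$. The $U$-damages of the strands $S_D$ sum to at most $40\cdot 2^i$. So all but two of them have $D$-damage at most $40\cdot2^i$. At most twelve pieces are spoiled, and $p\ge100$. Thus at least $p/2$ pieces are unspoiled and satisfy the damage bound.

We recurse on $S_D$ in every frame of every piece $D$, and record the main paths of the cycles returned. By induction and Lemma~\ref{lem:reroute}, some valid cycle of $J$ contains recorded paths from different pieces with a total of at least
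\[
\frac p2\cdot\frac{c_0}{4}\cdot\frac{\mu^{1-\gamma}\val(S)}{12}\ge c_0\val(S)
\]
vertices. We find such a cycle by applying (T1) to every choice of at most one recorded path per piece.

A call whose hypotheses fail is abandoned as soon as one of its steps cannot be carried out. Every call makes a bounded number of recursive calls, on strands of at most half the size. So the running time is polynomial.
\end{proof}

From now on we fix $k_*$ with $k_*^\gamma\ge4/c_0$ and $k_*>16K^2$. In particular, a bead of level at least one has more than $4K$ vertices.

\section{Finding a Cycle of Length $n^{1-\eps}$}

Let $k_0$ be a large constant, fixed in the next proof, and let $r=\ceil{12/\delta}$. A {\em state} is a tower together with $m$ disjoint strands of its top level that have the same number $k\ge k_0$ of beads and no common child. Their common size $\sigma$ is the {\em size} of the state, and $m\sigma^{1+\eps}$ is its {\em potential}. Our plan is to increase the size repeatedly without decreasing the potential.

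\subsection{Merging or Separating}

\begin{lemma}\label{lem:ms}
There is a constant $c>0$, and for every constant $g$ there is a constant $C_g$, for which the following holds. Given a state of size $\sigma$ with $m\ge C_g$ strands, each with $w$ marked vertices, we can find one of the following.
\begin{enumerate}
\item[(a)] A state whose size and potential are at least $g$ times those of the given state.
\item[(b)] A new top level and $\nu\ge m/C_g$ disjoint cycles, separated by at most $K\nu$ vertices. Each cycle carries three disjoint beads of the new level, and at most $r$ of all these beads belong to one cell.
\item[(c)] A new top level whose bodies form a system of $\nu=100m$ pieces in $G$ with at most $4m$ hubs.
\end{enumerate}
In (b) and (c), the new cells have size at least $c\sigma$, and each cycle or piece contains at least $cw$ marked vertices.
\end{lemma}

In (c), the hubs and the sets $X_D$ together separate the pieces, and they have at most $404m\le K\nu$ vertices.

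\begin{proof}
Let the strands have $k$ beads of cells of size $s$, and put $\lambda=\ceil{s^{1-\eps}}$, $\kappa=\floor{k/530}$ and $\kappa'=\floor{\kappa/6}$. Shorten each strand and cut it into 530 {\em parts} with $\kappa$ beads each. Group the parts into $106m$ {\em windows} of five consecutive parts.

Every new cell will have as its spine a substrand with $\kappa'$ beads, so its size is $s'=\kappa's=\Omega(\sigma)$. We have $\kappa\lambda\ge\kappa^\eps(s')^{1-\eps}$. So we can fix $k_0$ such that $\kappa'\ge k_*$ and such that $\floor{\kappa\lambda/(8r)}$ vertices suffice for a bead of a new cell. All new beads below have at least this many marked vertices.

We grow a subgraph $\Gamma$ of maximum degree three, starting from the union of the strands. Let $Z$ be its set of vertices of degree three. A part is {\em free} if it meets neither $Z$ nor a cycle of $\Gamma$. A {\em link} is a path that shares with $\Gamma$ only its two ends, both outside $Z$. We add a link whenever it joins two components of $\Gamma$ or closes a cycle that contains a free part. We stop when no such link exists, or as soon as $m$ parts are contained in cycles. At most $m$ links of each kind are added. So $|Z|\le4m$, and the cycle space of $\Gamma$ has dimension at most $m$.

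\heading{Case 1} $m$ parts are contained in cycles. Make them the bodies of the new cells, and cut each of them into $r$ beads. At least $rm/2$ of these beads avoid $Z$. A random element of the cycle space contains each such bead with probability $1/2$, and it is a union of at most $m$ disjoint cycles. So we find at most $m$ disjoint cycles carrying $rm/4$ beads.

\heading{Case 2} Fewer than $m$ parts are contained in cycles. A part that is not free meets $Z$ or is contained in a cycle. Hence at least $101m$ windows consist of free parts.

Let $S_1,\dots,S_5$ be such a window. No link leads from $S_2\cup S_3\cup S_4$ to a vertex outside the window, since it would join two components or close a cycle containing $S_1$ or $S_5$. Let the {\em region} of the window consist of the window and the components of $G-V(\Gamma)$ adjacent to $S_2\cup S_3\cup S_4$. Then the regions are connected, disjoint from each other, and disjoint from $Z$. Moreover, every edge leaving a region from a vertex outside $S_1\cup S_5$ ends in $Z$.

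Apply Lemma~\ref{lem:chain} to each of these windows inside its region. If we get $m$ cycles, make their regions the bodies of the new cells, and cut each cycle into $r$ beads. Otherwise we get a set $X_3$ in $100m$ regions. Some component of $S_3-X_3$ contains $\kappa'$ beads. The component $D_3$ that contains it avoids $S_1\cup S_5$, so its neighbours in $G$ lie in $X_3\cup Z$. These sets $D_3$ give (c).

\medskip
It remains to treat $m'\le m$ disjoint cycles that carry at least $rm/4\ge3m/\delta$ beads, at most $r$ per cell. Apply Lemma~\ref{lem:merge} repeatedly, as long as the current number $m'$ of cycles exceeds $m/C$, where $C$ is a large constant depending on $g$. The cycles always carry at least $(rm/4)(m'/m)^{\eps/4}$ beads, and hence at least $3/\delta$ on average. So outcome (2) of that lemma gives (b).

Otherwise we reach $x=m/m'\ge C$. Number the beads of each cell from 1 to $r$, and keep those with the most frequent number. At least $mx^{-\eps/4}/4$ beads remain, from distinct cells. The $m'$ cycles therefore contain $m'$ disjoint strands with $\floor{x^{1-\eps/4}/8}$ of these beads each. The size has grown by a factor $\Omega(x^{1-\eps/4})$ and the potential by a factor $\Omega(x^{(1-\eps/4)(1+\eps)-1})$. Both exponents are positive, so for large $C$ we have (a).
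\end{proof}

\subsection{From Seeds to Strands}

A {\em seed set} is a family of disjoint beads, called seeds, of distinct cells of the top level of a tower. We assume that this level is not level 0. The set is {\em $(N,\varphi,t,L)$-linkable} if it has at most $N$ seeds and $G$ has at least $\varphi N/t$ disjoint paths, each of which contains $t$ seeds and meets at most $L$ seeds. The algorithm does not know these paths.

\begin{lemma}\label{lem:seeds}
For all constants $\Lambda\ge1$ and $0<\varphi\le1$ there is an integer $t=t(\Lambda,\varphi)$ such that the following holds for every constant $L$ and all sufficiently large $N$. Given an $(N,\varphi,t,L)$-linkable seed set whose cells have size $s$, we can find a state of size at least $\Lambda s$ and potential at least $\Lambda Ns^{1+\eps}$.
\end{lemma}

\begin{proof}
Let $C_1=40K/c$, with $c$ from Lemma~\ref{lem:ms}. Choose $t$ so large that $t_1=\floor{t/10}$ and $t_0=\floor{\varphi t/(4C_1+8)}$ are at least $k_0$ and $\varphi t_0^\eps\ge4\Lambda$. Put
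\[
f_1=3t\,2^Lf(t_1)/\varphi,\qquad g=\Lambda f_1,\qquad T=2f_1C_g .
\]
For the analysis, fix $\ceil{\varphi N/t}$ of the promised paths, and $t$ {\em designated} seeds on each. The algorithm works in rounds. It maintains a set of {\em remaining} seeds, initially all of them, and a vertex set $Z$, initially empty.

\heading{One round} Select each remaining seed with probability $1/2$, with $L$-wise independence. Replace each selected seed by a terminal edge between its ends, deleting its inner vertices, and apply Lemma~\ref{lem:pack} with parameter $t_1$.

Suppose that at least half of the designated seeds remain. Then a third of the fixed paths have at least $t/4\ge2t_1+1$ remaining designated seeds. With probability at least $2^{-L}$, these are exactly the selected seeds among those that such a path meets. So for some point of the sample space we find $N/f_1$ disjoint strands with $t_1$ remaining seeds each. If no point gives that many, we stop the rounds.

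Apply Lemma~\ref{lem:ms} to these strands with the constant $g$. In outcome (a) we are done. Otherwise we get $\nu\ge N/(f_1C_g)$ disjoint sets separated by a set $Z'$ with $|Z'|\le K\nu$. For each of them consider the union of the components of $G-Z'$ that meet it. At least $\nu/2$ of these unions contain at most $T$ remaining seeds. We {\em capture} all remaining seeds inside these unions, discard the remaining seeds that meet $Z'$, and add $Z'$ to $Z$. The new level of the tower is forgotten.

All marked vertices of the corresponding $\nu/2$ sets belong to seeds captured or discarded in this round. So there are at least $ct_1\nu/2$ such seeds. Summing over the rounds gives $|Z|\le2KN/(ct_1)\le C_1N/t$.

\heading{After the rounds} Every component of $G-Z$ contains at most $T$ captured seeds. Indeed, consider the first round in which one of them was captured. The component lies in one union of that round, and all its captured seeds were still remaining at the start of that round. So by (T1) we can find a largest family of disjoint paths in $G-Z$ that contain $t_0$ captured seeds each.

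At least $\varphi N/2$ designated seeds were captured or discarded, and at most $|Z|$ of them meet $Z$. Deleting $Z$ from the fixed paths leaves at most $(C_1+2)N/t$ paths. Cutting these into paths with $t_0$ captured seeds each, we retain at least
\[
\varphi N/2-t_0(C_1+2)N/t\ge\varphi N/4
\]
seeds. The family we find is therefore a state of size $t_0s\ge\Lambda s$ and potential at least $(\varphi/4)t_0^\eps Ns^{1+\eps}\ge\Lambda Ns^{1+\eps}$.
\end{proof}

\subsection{Finding Seeds}

Let $G$ have a Hamiltonian cycle $H$. It is used only in the analysis.

\begin{lemma}\label{lem:find}
Fix a constant $\Lambda\ge1$. Given outcome (b) or (c) of Lemma~\ref{lem:ms} with $\nu$ sufficiently large, we can find a bounded number of seed sets on the new level, with parameters $N\ge\nu$, $\varphi$ and $L$, such that one of them is $(N,\varphi,t(\Lambda,\varphi),L)$-linkable. The values $\varphi$ and $L$ come from a fixed finite set.
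\end{lemma}

\begin{proof}
{\bf Outcome (c).} Let $Z$ be the hub set, and let the spines of the new cells have level $i$. A descendant of the spine of $D$ that is split by $D$ has a vertex of $X_D\cup Z$ in its body. The vertices of $X_D$ account for $D$-damage at most $8\cdot2^i$. Those of $Z$ account for at most $8m\cdot2^i$, summed over all pieces. At most $8m$ pieces are spoiled. Hence at least $90m$ pieces are unspoiled and have a spine of $D$-damage at most $40\cdot2^i$.

Run Lemma~\ref{lem:convert} on the spine of every piece in each of its frames. For the $90m$ pieces above, every good frame yields a main path that is a bead of the new cell, by~\eqref{eq:spine} and $k_*^\gamma\ge4/c_0$. Number the frames of each piece. For $a\le50$, let the $a$-th seed set consist of the beads obtained from the frames with number $a$.

By Lemma~\ref{lem:reroute}, a single cycle contains a bead from each of the $90m$ pieces. So it contains at least $1.8m$ seeds of one seed set. Put $N=100m$, $\varphi=1/200$ and $t=t(\Lambda,\varphi)$. Take $\ceil{m/t}$ disjoint subpaths of this cycle with $t$ seeds each. The cycle enters pieces at most $404m$ times, so half of these paths meet at most $L=810t$ seeds. This is the required linkability.

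\heading{Outcome (b)} Put $\rho=4K$, $N=3\nu$ and $d_0=1$, and define
\[
\varphi_j=\frac1{200\rho^2rd_j},\qquad d_{j+1}=\frac{\rho\,t(\Lambda,\varphi_j)}{\varphi_j}\qquad(0\le j<2\rho).
\]
Number the given beads of each cell from 1 to $r$. We list the $r$ seed sets formed by the beads with a common number, each with all the parameter pairs $(\varphi_j,3d_{j+1})$.

Go around $H$ and record, for each vertex on one of the $\nu$ cycles, which cycle it is on. A {\em run} is a maximal interval of equal entries in this cyclic sequence. The subpath of $H$ joining two consecutive runs meets the separator. So there are between $\nu$ and $2K\nu$ runs, and at least $\nu/2$ cycles have at most $\rho$ runs.

For such a cycle, consider the at most $\rho$ {\em gaps} between its cyclically consecutive runs, measured by their positions in the sequence of all runs. The $2\rho$ intervals $(d_j,d_{j+1}]$ are disjoint. So for some $j$, at least $\nu/4$ of these cycles have no gap in $(d_j,d_{j+1}]$. Write $d=d_j$, $\ell=d_{j+1}$, $\varphi=\varphi_j$ and $t=t(\Lambda,\varphi)$.

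Since $\nu$ is large, each of these cycles has a gap larger than $\ell$. Its runs thus fall into {\em clumps}, each spanning at most $\rho d$ positions, with gaps larger than $\ell$ between them. The cycle has more than $\rho$ vertices, so some clump contains two of its vertices. Fix one such clump and call it {\em main}. Greedily choose $\nu/(8\rho d)$ of the cycles whose main clumps span disjoint intervals.

Divide the sequence of runs into at most $2\rho\nu/\ell$ intervals of at most $\ell$ runs each, without dividing a chosen main clump. They correspond to disjoint subpaths of $H$, which we call {\em segments}. The segment containing a chosen main clump contains no other run of that cycle.

Keep each segment independently with probability $1/(2\rho)$. Call a chosen cycle {\em isolated} if the segment of its main clump is kept and no other segment that meets the cycle is kept. This has probability at least $1/(4\rho)$. Fix an outcome with at least $\nu/(32\rho^2d)$ isolated cycles.

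For each isolated cycle $C$, let $x$ and $y$ be its first and last vertex in its main clump. One of the three beads of $C$ avoids $x$ and $y$. Replace the subpath of the segment between $x$ and $y$ by the $x$--$y$ path of $C$ that contains this bead. No kept segment meets $C$ elsewhere, and the replaced subpaths are disjoint. So the kept segments remain disjoint paths.

They now contain at least $\nu/(32\rho^2rd)\ge2\varphi N$ seeds of one seed set. Cutting them into paths with $t$ of these seeds each loses at most $2\rho\nu t/\ell\le\varphi N$ seeds. Each resulting path meets at most $\ell$ cycles, and hence at most $3\ell$ seeds.
\end{proof}

\subsection{The Algorithm}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm that, given an undirected Hamiltonian graph on $n$ vertices, finds a cycle of length at least $n^{1-\eps}$.
\end{theorem}

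\begin{proof}
Let level 0 of the tower consist of all vertices. Take a maximal family of disjoint paths with $k_0$ vertices. The cycle $H$ contains $\floor{n/k_0}$ disjoint such paths, and each of ours meets at most $k_0$ of them. So we have a state of potential $\Omega(n)$.

Let $C_2$ be the constant of Lemma~\ref{lem:ms} for $g=2$. Choose $\Lambda$ with $\Lambda c\ge2$ and $\Lambda c^{1+\eps}\ge C_2$, and let $m_0$ be a sufficiently large constant. Consider a state of size $\sigma$ with $m\ge m_0$ strands, and apply Lemma~\ref{lem:ms} with $g=2$. In outcome (a) we pass to the new state. Otherwise we apply Lemma~\ref{lem:find}, and run Lemma~\ref{lem:seeds} on every listed seed set with its parameters. One of these runs returns a state of size at least $\Lambda c\sigma\ge2\sigma$ and potential at least
\[
\Lambda\,(m/C_2)\,(c\sigma)^{1+\eps}\ge m\sigma^{1+\eps}.
\]
Both bounds can be checked, so we pass to such a state.

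Each step at least doubles the size and does not decrease the potential. After at most $\log_2n$ steps we have $m<m_0$, and hence $\sigma=\Omega(n^{1/(1+\eps)})$. Apply Lemma~\ref{lem:convert} to one of the strands, with $G$ itself as the frame. The damage is zero and the value is at least $\sigma^{1-\eps}$. We get a cycle of length $\Omega(n^{(1-\eps)/(1+\eps)})=\Omega(n^{1-2\eps})$. To obtain the statement, run this algorithm with $\eps/3$ in place of $\eps$, and use exhaustive search when $n$ is bounded.
\end{proof}

\section{Corollaries}\label{sec:cor}

\subsection{Trees with Few Leaves}

\begin{corollary}\label{cor:tree}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm that, given $l\ge2$ and an $n$-vertex graph that has a spanning tree with at most $l$ leaves, finds a subtree with at most $l$ leaves and at least $n^{1-\eps}$ vertices.
\end{corollary}

\begin{proof}
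We may assume that $n$ is large. If $l\ge n^{1-\eps}$, any subtree on $\ceil{n^{1-\eps}}$ vertices will do. Otherwise, note that the spanning tree can be partitioned into at most $l-1$ paths. So adding $l-1$ universal vertices makes the graph Hamiltonian. Find a cycle of length $n^{1-\eps/2}$ by Theorem~\ref{thm:main} and delete the new vertices from it.

At most $l-1$ paths remain. The $\floor{l/2}$ longest of them have at least $(n^{1-\eps/2}-l)/2\ge n^{1-\eps}$ vertices in total. Extend them to a spanning tree of $G$, and repeatedly delete leaves that lie on none of them. Every leaf of the resulting tree is an end of one of these paths.
\end{proof}

\subsection{Long Paths}

Taking $l=2$ in Corollary~\ref{cor:tree} gives the following.

\begin{corollary}
For every fixed $\eps>0$, a path with at least $n^{1-\eps}$ vertices can be found in deterministic polynomial time in any undirected $n$-vertex graph that has a Hamiltonian path.
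\end{corollary}

\end{document}
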